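# CONICAL SINGULARITIES AND $L^2$-COHOMOLOGY OF HYPERKÄHLER QUOTIENTS

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

Let a compact Lie group $K$ act on a hyperkähler manifold $M$, with hyperkähler moment map $\mu$, and let $X=\mu^{-1}(0)/K$. If $K$ acts freely on $\mu^{-1}(0)$, then $X$ is a hyperkähler manifold [HKLR]. In general $X$ is singular, and it is partitioned by orbit type into hyperkähler manifolds [DS]. A basic infinite-dimensional example is Hitchin's moduli space of Higgs bundles [Hi], when rank and degree are not coprime.

The complex structure near the singularities is understood. Mayrand [M] proved that $X$ is locally biholomorphic to the hyperkähler quotient of a quaternionic vector space, and Fan [F1, F2] proved the same for Higgs bundles. These local models give no estimate for the metric.

Such an estimate is needed in the program of Cheeger, Goresky and MacPherson [CGM], according to which square-integrable forms on the smooth part of a singular space should compute its intersection cohomology. Cheeger [C] proved this for conical metrics, and Sjamaar [S1] for orbit spaces of compact groups. We regard the case of symplectic quotients of manifolds as known too, because the equivariant Darboux theorem provides smooth conical coordinates [SL]. That method is not available for a hyperkähler quotient: the three symplectic forms determine the metric, so they cannot all be made constant unless $M$ is flat. This leaves the following question.

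$$\text{Is the metric of a singular hyperkähler quotient conical, and do its }L^2\text{ forms compute intersection cohomology?}\tag{0.1}$$

We will show that both answers are affirmative. Every point of $X$ has a neighborhood biholomorphic to a neighborhood of the vertex in a flat hyperkähler quotient $(X_0,g_0)$, in such a way that

$$(1-Cr)\,g_0\le g\le(1+Cr)\,g_0 .\tag{0.2}$$

Here $g$ is the metric of $X$ and $r$ is the distance from the vertex. One constant $C$ works on all strata, arbitrarily close to the singular set. We deduce that the complex of sheaves of $L^2$ forms on any stratum is the intersection complex of its closure. There is no restriction on $K$ or on the stabilizers; as in [M], we assume only that the action extends to the complexified group.

The same results hold for Hitchin's metric. They also hold for moduli spaces of semistable sheaves on a $K3$ surface, with the metric given by their G.I.T. construction. These spaces are compact, so the $L^2$-cohomology of the stable locus is the intersection cohomology of its closure.

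As far as we know, these statements are new. The closest metric results we know concern flat quotients defined by quivers [DR], isolated singularities of Calabi-Yau metrics [HS], and Kähler potentials near certain non-isolated singularities [CS]. We say nothing about the growth of forms at infinity, or about the original conjecture of [CGM] for the restriction of the Fubini-Study metric to a projective variety.

We deduce (0.2) from a theorem on arbitrary Kähler quotients. In a holomorphic slice there are two moment maps, the true one and a quadratic one. A zero of the second must be moved to a zero of the first by an element of the complex group, and this element must be close to the identity. The implicit function theorem does not give this, because the operator to be inverted degenerates along every singular stratum. We show that the solution of the linearized equation is nevertheless bounded. The proof alternates taking slices and blowing up fixed loci, like Kirwan's desingularization [K], but with real blow-ups.

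### Organization of the paper.

§1. We compare the metric of a Kähler quotient with the flat model, in any holomorphic slice.

§2. We apply the comparison to hyperkähler quotients, to Higgs bundles and to sheaves on a $K3$ surface.

§3. We compute $L^2$-cohomology.

### Notation used throughout the paper.

The Lie algebra of a compact group carries an invariant inner product, and its complexified group is viewed as a group of matrices. If $\xi$ is in the Lie algebra, $\xi x$ is the corresponding tangent vector at $x$. Moment maps are equivariant and satisfy $d\langle\mu,\xi\rangle=\omega(\xi x,\cdot)$. The complex structure is $I$, and $\omega(v,Iv)=|v|^2$.

If $V$ is a unitary representation of a compact group $H$, then $\omega_0$ is its constant Kähler form and $\mu_0$ is its quadratic moment map. We let $g_0$ be the quotient metric on $V/\!/H^{\mathbf C}=\mu_0^{-1}(0)/H$, and $r$ the function induced by the norm of $V$.

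Strata are connected components of orbit-type sets. Intersection complexes have complex coefficients and start in degree $0$.

## 1. The quotient metric in a holomorphic slice.

### 1.1. Kähler quotients and slices.

Let $G=K^{\mathbf C}$ act holomorphically on a Kähler manifold $(M,\omega)$. Assume that $K$ preserves $\omega$ and has a moment map $\mu$. We recall some results of Heinzner-Loose [HL] and Sjamaar [S2].

The points whose orbit closure meets $\mu^{-1}(0)$ form an open set. It has an analytic quotient $M/\!/G$, homeomorphic to $\mu^{-1}(0)/K$. The points of $G\cdot\mu^{-1}(0)$ are called polystable. Each stratum of $M/\!/G$ is a Kähler manifold, and its metric $g$ is computed as follows. Let $y(\tau)$ be a smooth curve of polystable points of constant orbit type, with $\mu(y(0))=0$. The velocity of its image in $M/\!/G$ has length

$$\operatorname{dist}\big(\dot y(0),\ \mathfrak g\,y(0)\big).\tag{1.1.1}$$

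Let $\mu(p)=0$, and let $H$ be the stabilizer of $p$ in $K$. The stabilizer in $G$ is then $H^{\mathbf C}$. Write $\mathfrak k=\mathfrak h\oplus\mathfrak m$ orthogonally. A *slice* at $p$ is an $H$-equivariant holomorphic germ
$$\psi\colon(V,0)\to(M,p),$$
where $V$ is a complex representation of $H$, such that $d\psi_0$ induces an isomorphism $V\cong T_pM/\mathfrak gp$. We give $V$ the quotient norm.

By the holomorphic slice theorem, slices exist, and $\psi$ induces an isomorphism of stratified germs
$$\overline\psi\colon (V/\!/H^{\mathbf C},0)\to(M/\!/G,[p]).$$
Moreover the stabilizer of $\psi(x)$ in $G$ is conjugate to the stabilizer of $x$ in $H^{\mathbf C}$. These properties hold for every slice. Indeed, any other slice has the form $\exp(\eta(x))\psi(\chi(x))$, where $\eta(x)\in\mathfrak m_{\mathbf C}$ and $\chi$ is an $H$-equivariant automorphism of the germ $(V,0)$. Such a $\chi$ and its inverse extend $H^{\mathbf C}$-equivariantly [S2, §1].

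**(1.1.2) Theorem.** *Let $\psi$ be any slice at $p$. There are $\varepsilon,C>0$ such that, on all strata of $\{r<\varepsilon\}\subset V/\!/H^{\mathbf C}$,*
$$(1-Cr)\,g_0\le\overline\psi^{\,*}g\le(1+Cr)\,g_0 .$$

The proof occupies the next three subsections.

### 1.2. Bounded projections onto orbits.

A bilinear form $b$ will be called *positive* if $b(v,v)>0$ for $v\ne0$. It need not be symmetric.

**(1.2.1) Lemma.** *Let a compact Lie group $K$ act on a manifold $N$. Let $b$ be a smooth invariant positive bilinear form on $TN$, and let $\alpha$ be a smooth invariant one-form. For every compact $A\subset N$ there is a constant $C$ with the following property. For each $x\in A$ there exists $\delta\in\mathfrak k$ with $|\delta|\le C$ and*
$$b(\delta x,\xi x)=\alpha(\xi x)\qquad\text{for all }\xi\in\mathfrak k.\tag{1.2.2}$$

A solution exists at each point because $b$ is positive. The content of the lemma is that the bound survives where the dimension of the orbits drops. For a torus acting on $\mathbf C^n$, with the Euclidean metric and $\alpha=\sum c_j|z_j|^2d\theta_j$, this is the boundedness of scaled projections due to Dikin, Stewart and Todd; see [St].

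**Proof.** It suffices to find a bound near each $p\in N$. Closed subgroups of $K$ satisfy the descending chain condition. We may therefore assume that the lemma holds for all actions of proper closed subgroups.

*I. The point $p$ is not fixed by $K$.* Let $H$ be its stabilizer, write $\mathfrak k=\mathfrak h\oplus\mathfrak m$, and let $S$ be a smooth $H$-invariant slice through $p$. By equivariance we need only treat $x\in S$ near $p$. At such a point $\mathfrak m\to\mathfrak mx$ is injective and $T_xN=T_xS\oplus\mathfrak mx$.

For $v\in T_xS$ define $Qv\in\mathfrak m$, and define $a\in\mathfrak m$, by
$$b\big(v-(Qv)x,\eta x\big)=0,\qquad b(ax,\eta x)=\alpha(\eta x)\qquad\text{for all }\eta\in\mathfrak m.$$
Both $Q$ and $a$ depend smoothly and $H$-equivariantly on $x$. For $v,w\in T_xS$ set
$$b'(v,w):=b\big(v-(Qv)x,w\big),\qquad\alpha'(w):=\alpha(w)-b(ax,w).$$
The form $b'$ is positive, because $b'(v,v)=b(v-(Qv)x,\,v-(Qv)x)$.

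The lemma for $H$ acting on $S$ gives a bounded $\delta'\in\mathfrak h$ such that $b'(\delta'x,\zeta x)=\alpha'(\zeta x)$ for all $\zeta\in\mathfrak h$. Put
$$\delta:=\delta'-Q(\delta'x)+a.$$
This is bounded. It satisfies (1.2.2) for $\xi\in\mathfrak m$ by the definitions of $Q$ and $a$, and for $\xi\in\mathfrak h$ by the choice of $\delta'$.

*II. The point $p$ is fixed by $K$.* Identify a neighborhood of $p$ with a neighborhood of $0$ in an orthogonal representation $U\oplus W$, where $K$ acts trivially on $U$ and $W^K=0$. Orbits are tangent to $W$, so only the restrictions of $b$ and $\alpha$ to $W$ matter. At points $(u,0)$ we take $\delta=0$.

The covector $\alpha_{(u,0)}|_W$ is invariant, hence zero. Thus for unit vectors $w\in W$ we can write
$$\alpha_{(u,\rho w)}|_W=\rho\,\widetilde\alpha_{(u,\rho,w)},$$
where $\widetilde\alpha$ is smooth, also at $\rho=0$. Let $\widetilde N$ be the manifold of triples $(u,\rho,w)$, with $u$ and $\rho\in\mathbf R$ small and $w$ in the unit sphere of $W$. Give it the positive form $du^2+d\rho^2+b_{(u,\rho w)}$ and the one-form $\widetilde\alpha$; here $b$ and $\widetilde\alpha$ are restricted to the tangent spaces of the sphere.

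The group $K$ has no fixed point on $\widetilde N$. By Step I and compactness of the sphere, for small $(u,\rho)$ there is a bounded $\delta$ with
$$b_{(u,\rho w)}(\delta w,\xi w)=\widetilde\alpha_{(u,\rho,w)}(\xi w)\qquad\text{for all }\xi\in\mathfrak k.$$
Multiplying by $\rho^2$ gives (1.2.2) at $(u,\rho w)$. **q.e.d.**

### 1.3. Moving the zeros of a moment map.

Let $V$ be a unitary representation of a compact group $H$. Let $\Omega$ be a smooth invariant closed two-form near $0\in V$ which equals $\omega_0$ at the origin. We do not assume that $\Omega$ has type $(1,1)$. Let $\nu$ be a moment map for $\Omega$ with $\nu(0)=0$.

**(1.3.1) Proposition.** *There are $\varepsilon,C>0$ such that, for every $x\in\mu_0^{-1}(0)$ with $|x|<\varepsilon$, there exists $h\in H^{\mathbf C}$ with*
$$\nu(hx)=0,\qquad\|h-1\|\le C|x|.$$

**Proof.** For $0\le t\le1$ set
$$\Omega_t:=\omega_0+t(\Omega-\omega_0),\qquad\nu_t:=\mu_0+t(\nu-\mu_0).$$
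Let $\alpha$ be the primitive of $\Omega-\omega_0$ given by the radial homotopy formula. It is invariant and vanishes to second order at $0$. By Cartan's formula,
$$\langle\nu(y)-\mu_0(y),\xi\rangle=-\alpha(\xi y).\tag{1.3.2}$$
Near $0$ the forms $b_t(v,w):=\Omega_t(w,Iv)$ are positive.

*I. The linearized equation.* We claim that for $0\le t\le1$ and small $y\in V$ there is $\delta\in\mathfrak h$ with
$$b_t(\delta y,\xi y)=\alpha(\xi y)\quad\text{for all }\xi\in\mathfrak h,\qquad|\delta|\le C_1|y|.\tag{1.3.3}$$
Write $y=\rho w$ with $|w|=1$. Then $\alpha_{\rho w}=\rho^2\widetilde\alpha_{(\rho,w)}$ with $\widetilde\alpha$ smooth. Apply Lemma (1.2.1) to the manifold of triples $(t,\rho,w)$, with the forms induced by $b_t$ and $\widetilde\alpha$ as in Step II of its proof. We get a bounded $\widetilde\delta$ with $(b_t)_{\rho w}(\widetilde\delta w,\xi w)=\widetilde\alpha(\xi w)$ for all $\xi$. Then $\delta:=\rho\widetilde\delta$ satisfies (1.3.3).

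*II. A smooth choice of solution.* Fix $x\in\mu_0^{-1}(0)$, and let $F\subset H$ be its stabilizer. The stabilizer of $x$ in $\mathfrak h_{\mathbf C}$ is $\mathfrak f_{\mathbf C}$. Let $\mathfrak l\subset\mathfrak h$ be the subalgebra fixed by $F$, and let $L\subset H^{\mathbf C}$ be the connected subgroup with Lie algebra $\mathfrak l_{\mathbf C}$. Let $\mathfrak l'$ be the orthogonal complement of $\mathfrak f\cap\mathfrak l$ in $\mathfrak l$.

Let $y=hx$ with $h\in L$. Since $L$ commutes with $F$, the point $y$ is fixed by $F$, and its stabilizer in $\mathfrak l_{\mathbf C}$ is $(\mathfrak f\cap\mathfrak l)_{\mathbf C}$. Hence $\mathfrak l'\to\mathfrak l'y$ is injective.

Average a solution of (1.3.3) over $F$, and project it to $\mathfrak l'$. Neither operation increases the norm or affects the equation. So (1.3.3) has a solution $\delta(t,h)\in\mathfrak l'$. It is already determined by the equations with $\xi\in\mathfrak l'$, which form an invertible linear system. Therefore $\delta(t,h)$ is smooth in $(t,h)$.

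*III. Integration.* Solve in $L$ the differential equation
$$\dot h=i\,\delta(t,h)\,h,\qquad h(0)=1.$$
As long as $|h(t)x|\le2|x|$ we have $|\delta|\le2C_1|x|$. Thus for $|x|$ below a fixed bound the solution exists on $[0,1]$, and $\|h(t)-1\|\le C|x|$. The constants do not depend on $x$ or $F$.

Put $y=h(t)x$. By (1.3.2) and (1.3.3), for every $\xi\in\mathfrak h$,
$$\frac d{dt}\langle\nu_t(y),\xi\rangle=-\alpha(\xi y)+\Omega_t(\xi y,I\delta y)=0.$$
Since $\nu_0(x)=0$, we get $\nu(h(1)x)=0$. **q.e.d.**

### 1.4. Proof of Theorem (1.1.2).

*I. Reduction to the stabilizer.* This step is standard; we follow Székelyhidi [Sz]. The derivative of
$$\mathfrak m\ni s\longmapsto\mu(\exp(is)p)|_{\mathfrak m}$$
at $0$ is the positive definite form $\omega(\xi p,I\eta p)$. By the implicit function theorem there is a smooth $H$-equivariant germ $s\colon(V,0)\to(\mathfrak m,0)$ such that the map
$$\Psi(x):=\exp(is(x))\,\psi(x)$$
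satisfies $\mu(\Psi(x))|_{\mathfrak m}=0$.

Set $\Omega:=\Psi^*\omega$ and $\nu:=(\mu\circ\Psi)|_{\mathfrak h}$. Then $\nu$ is a moment map for $\Omega$, and $\nu(x)=0$ implies $\mu(\Psi(x))=0$.

The vector $d\Psi_0(v)$ is congruent to $d\psi_0(v)$ modulo $\mathfrak gp$, and it lies in
$$\ker d\mu_p=\mathfrak kp\oplus(\mathfrak gp)^\perp.$$
The kernel of $\omega$ on this space is $\mathfrak kp$. Hence $\Omega$ equals $\omega_0$ at the origin, and Proposition (1.3.1) applies.

Let $x\in\mu_0^{-1}(0)$ be small, let $h$ be given by that proposition, and put $\gamma:=\exp(is(hx))\,h$. Since $\psi(hx)=h\psi(x)$, we obtain
$$\mu(\gamma\psi(x))=0,\qquad\|\gamma-1\|=O(|x|).\tag{1.4.1}$$

*II. Comparison of norms at $\psi(x)$.* For $w\in V$ let
$$N_x(w):=\operatorname{dist}\big(d\psi_x(w),\ \mathfrak m_{\mathbf C}\psi(x)\big).$$
This is a smooth family of Hermitian norms on $V$, and $N_0$ is the given norm. So
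$$N_x(w)=(1+O(|x|))\,|w|.\tag{1.4.2}$$
Now $\mathfrak g\psi(x)=d\psi_x(\mathfrak h_{\mathbf C}x)+\mathfrak m_{\mathbf C}\psi(x)$. Minimizing (1.4.2) over $w\in v+\mathfrak h_{\mathbf C}x$ gives, for every $v\in V$,
$$\operatorname{dist}\big(d\psi_x(v),\mathfrak g\psi(x)\big)=(1+O(|x|))\operatorname{dist}(v,\mathfrak h_{\mathbf C}x).\tag{1.4.3}$$

*III. Conclusion.* A tangent vector to a stratum of $V/\!/H^{\mathbf C}$ is represented by a curve $x(\tau)$ in $\mu_0^{-1}(0)$ of constant orbit type. Put $x=x(0)$ and $v=\dot x(0)$. The $g_0$-length of the vector is $\operatorname{dist}(v,\mathfrak h_{\mathbf C}x)$.

Its image under $\overline\psi$ is represented by $\gamma\psi(x(\tau))$, where $\gamma$ is chosen for $x$. This is a curve of polystable points of constant orbit type, and it starts in $\mu^{-1}(0)$. So its length is given by (1.1.1).

The differential of $\gamma$ carries $\mathfrak g\psi(x)$ onto $\mathfrak g\gamma\psi(x)$. By (1.4.1) it multiplies lengths by $1+O(|x|)$. The theorem now follows from (1.4.3). **q.e.d.**

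## 2. Three classes of spaces with conical singularities.

Let $W$ be a unitary representation of a compact group $H$ with $W^H=0$. Let $Z_0\subset W$ be a closed $H^{\mathbf C}$-invariant algebraic cone, and let $U$ be a Hermitian vector space. We call
$$U\times(Z_0/\!/H^{\mathbf C})\subset(U\oplus W)/\!/H^{\mathbf C}$$
a *flat model*. It inherits orbit-type strata and the metric $g_0$. The stratum through the origin is $U\times\{0\}$.

**(2.0.1) Definition.** Let $X$ be a complex space partitioned into connected complex manifolds, each with a Kähler metric $g$. We say that $X$ has *conical singularities* if every point has a neighborhood biholomorphic to a neighborhood of the origin in a flat model, by a map which sends the point to the origin, identifies the strata, and satisfies (0.2).

**(2.0.2) Theorem.** *The following spaces have conical singularities.*

1. *The quotient of a hyperkähler manifold $(M,I_1,I_2,I_3)$ by a compact group $K$, provided the action extends to an $I_1$-holomorphic action of $K^{\mathbf C}$.*
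2. *The moduli space of polystable Higgs bundles of given rank and degree on a compact Riemann surface of genus at least two, with Hitchin's metric.*
3. *The moduli space of semistable torsion-free sheaves with given Mukai vector on a polarized $K3$ surface, with the quotient of the Fubini-Study metric in Simpson's construction.*

*In cases 1 and 2 the flat model is the hyperkähler quotient of a quaternionic representation of the stabilizer.*

For cases 1 and 3 we use the following consequence of Theorem (1.1.2).

**(2.0.3) Corollary.** *In the setting of §1.1, let $Z\subset M$ be a closed $G$-invariant analytic subset. Suppose that each $p\in Z\cap\mu^{-1}(0)$ has a slice $\psi$ such that, as germs,*
$$\psi^{-1}(Z)=U\times Z_0.$$
*Here $U$ is a linear subspace of $V^H$, and $Z_0$ is an invariant algebraic cone in $(V^H)^\perp$. Then $Z/\!/G$ has conical singularities.*

**Proof.** The map $\overline\psi$ identifies the germ of $Z/\!/G$ with the germ of a flat model. In particular the stratum through $[p]$ is smooth at $[p]$. The metrics on both sides are restrictions of those compared in Theorem (1.1.2). **q.e.d.**

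### 2.1. Hyperkähler quotients.

Let $\sigma=\omega_2+i\omega_3$ and $\mu_{\mathbf C}=\mu_2+i\mu_3$. The hyperkähler quotient is the Kähler quotient of $Z:=\mu_{\mathbf C}^{-1}(0)$ with respect to $\omega_1$. The slice we need is the one in Mayrand's normal form [M]. We rebuild it in order to keep track of its differential.

Let $\mu(p)=0$. The spaces $\mathfrak kp$, $I_1\mathfrak kp$, $I_2\mathfrak kp$, $I_3\mathfrak kp$ are mutually orthogonal. Let $E$ be the orthogonal complement of their sum; it is a quaternionic representation of $H$. Then
$$V:=(\mathfrak gp)^\perp=E\oplus I_2\mathfrak gp.$$
Choose a slice $\psi$ whose differential is the inclusion of $V$.

The holomorphic equivariant map $f:=(\mu_{\mathbf C}\circ\psi)|_{\mathfrak m}$ has a differential which vanishes on $E$ and is an isomorphism on $I_2\mathfrak gp$. After an equivariant change of coordinates tangent to the identity, we may assume that $f^{-1}(0)=E$.

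The restriction of $\psi^*\sigma$ to $E$ is then a holomorphic symplectic form near $0$, with moment map $(\mu_{\mathbf C}\circ\psi)|_{\mathfrak h}$. By the equivariant holomorphic Darboux theorem, another change of coordinates tangent to the identity makes this form constant. Its moment map becomes the quadratic complex moment map $q$ of $E$. Thus
$$\psi^{-1}(Z)=q^{-1}(0)\subset E.$$
The map $q$ does not involve the coordinates of $E^H$, so Corollary (2.0.3) applies with $U=E^H$. The resulting model is the hyperkähler quotient of $E$ by $H$. This proves case 1.

### 2.2. Higgs bundles.

Fix a Hermitian bundle on the surface. Let $\mathcal C$ be the affine space of pairs $(\bar\partial_A,\Phi)$ of Sobolev class $L^2_k$, with $k\ge2$, and give it the $L^2$ metric. Gauge transformations have class $L^2_{k+1}$. Let $\mu$ be the real moment map for the unitary gauge group.

For $y\in\mathcal C$ let $D_y$ be the infinitesimal action of the complex gauge group at $y$. Hitchin's metric is given by (1.1.1), with the image of $D_y$ in place of $\mathfrak gy$.

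Let $p$ be a solution of Hitchin's equations, with stabilizer $H$. Let $V$ be the space of harmonic infinitesimal deformations of $p$. It is a quaternionic representation of $H$, orthogonal to the image of $D_p$. Let $q$ be its quadratic complex moment map.

We use the following result of Fan [F1, F2]. The Kuranishi map is an $H$-equivariant holomorphic germ $\psi\colon(V,0)\to(\mathcal C,p)$, whose differential is the inclusion of $V$. It maps $q^{-1}(0)$ to Higgs bundles. It induces an isomorphism of stratified germs from $q^{-1}(0)/\!/H^{\mathbf C}$ to the moduli space.

We repeat the argument of §1.4. Take for $\mathfrak m$ the $L^2$-orthogonal complement of $\mathfrak h$ in the Lie algebra of the unitary gauge group. Finite dimensionality was used in three places.

*The implicit function theorem.* The operator in Step I is now a non-zero multiple of the Laplacian $D_p^*D_p$. It is an isomorphism between the complements of $\mathfrak h$ in $L^2_{k+1}$ and in $L^2_{k-1}$. So $s$, $\Psi$, $\Omega$ and $\nu$ are defined as before, on the finite-dimensional space $V$. Proposition (1.3.1) gives (1.4.1), with $\|\gamma-1\|=O(|x|)$ in $L^2_{k+1}$ and hence uniformly on the surface. If $q(x)=0$, then $\gamma\psi(x)$ solves Hitchin's equations.

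*The estimate (1.4.2).* Let $w\in V$ and $\eta\in\mathfrak m_{\mathbf C}$. The difference $\psi(x)-p$ is uniformly $O(|x|)$, and $\|\eta\|\le C\|D_p\eta\|$ in $L^2$. Therefore
$$\big\|d\psi_x(w)+D_{\psi(x)}\eta-(w+D_p\eta)\big\|\le C|x|\,\big(|w|+\|D_p\eta\|\big).$$
Since $w\perp D_p\eta$, taking the infimum over $\eta$ gives (1.4.2), and hence (1.4.3).

*The action of $\gamma$.* It acts on tangent vectors by pointwise conjugation, so it multiplies $L^2$ norms by $1+O(|x|)$.

Step III, applied to curves in $q^{-1}(0)\cap\mu_0^{-1}(0)$, now gives (0.2). This proves case 2.

### 2.3. Sheaves on a $K3$ surface.

By [Si] the moduli space is $Z/\!/\mathrm{PGL}(N)$, where $Z$ is a closed invariant subscheme of a Quot-scheme. It is embedded equivariantly in a projective space $M$, which we give a $\mathrm{PU}(N)$-invariant Fubini-Study metric.

Let $p\in Z\cap\mu^{-1}(0)$ correspond to the polystable sheaf $F$. Then $H^{\mathbf C}=\operatorname{Aut}(F)/\mathbf C^*$. For a slice $\psi$, the germ $\psi^{-1}(Z)$ is the versal deformation space of $F$; see O'Grady [O, (1.2.3)] for rank two and [KLS] in general.

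By the formality theorem [BZ, BMM], together with [AS, §4], this germ is equivariantly isomorphic to the germ of the cone
$$Y:=\{e\in\operatorname{Ext}^1(F,F)\mid e\cup e=0\}.$$
The Yoneda square is a quadratic moment map, so it does not involve the $H$-invariant coordinates. Hence $Y$ is the product of $\operatorname{Ext}^1(F,F)^H$ and a cone in the sum of the non-trivial isotypic components.

Extend the isomorphism $(Y,0)\to\psi^{-1}(Z)$ to a holomorphic germ $\operatorname{Ext}^1(F,F)\to V$, and average it over $H$. Its differential is injective, because $\operatorname{Ext}^1(F,F)$ is the Zariski tangent space of $Y$. Adding an invariant linear complement to the image of the differential, we get equivariant coordinates on $V$ in which $\psi^{-1}(Z)=Y$. Corollary (2.0.3) applies, and the proof of Theorem (2.0.2) is complete. **q.e.d.**

## 3. $L^2$-cohomology.

Let $X$ have conical singularities, let $S$ be a stratum, and let $Y$ be its closure. For $O\subset Y$ open, let $\mathcal L^k(O)$ be the space of measurable complex $k$-forms $\varphi$ on $O\cap S$ with the following property: $\varphi$ and its distributional differential are square-integrable on $O'\cap S$, for every $O'$ relatively compact in $O$. This defines a complex of sheaves $\mathcal L^\bullet$ on $Y$.

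**(3.0.1) Theorem.** *The complex $\mathcal L^\bullet$ is isomorphic, in the derived category, to the intersection complex $IC_Y$. If $Y$ is compact, then*
$$H^k_{(2)}(S)\cong IH^k(Y)\qquad\text{for all }k.$$

By Theorem (2.0.2), this answers Question (0.1). In case 3 of that theorem $Y$ is always compact. The computation below is Cheeger's [C]. We include it to show that nothing need be known in advance about the geometry of the links.

### 3.1. Cylinders and cones.

For a Riemannian manifold $N$, let $\mathcal A(N)$ be the complex of $L^2$ forms whose differential is $L^2$.

Let $J$ be an open interval, and choose $\chi\in C_c^\infty(J)$ with integral $1$. For a form $\varphi=a(r)+dr\wedge b(r)$ on $J\times N$ set
$$P\varphi:=\int\chi(s)\,a(s)\,ds,\qquad(R\varphi)(r):=\int\chi(s)\int_s^rb(u)\,du\,ds.$$
Then $dP=Pd$ and
$$\varphi-P\varphi=dR\varphi+Rd\varphi.\tag{3.1.1}$$
This is immediate for smooth forms. It extends by smoothing to forms which are locally $L^2$ together with their differential.

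Let $N'\subset N$ be open, and let $J'\subset J$ be a compact interval containing the support of $\chi$. Then $P$ and $R$ preserve square-integrability on $J'\times N'$. Consequently, taking the product with an interval does not change the cohomology of any complex of locally $L^2$ forms used below.

**(3.1.2) Lemma.** *Let $N$ have dimension $2n-1$, and assume that $H^n(\mathcal A(N))$ is finite-dimensional. Give $(0,\varepsilon)\times N$ the metric $dr^2+r^2g_N$. Let $\mathcal B$ be the complex of forms which are $L^2$, together with their differential, on $(0,\varepsilon')\times N$ for all $\varepsilon'<\varepsilon$. Then $H^k(\mathcal B)=0$ for $k\ge n$, and $P$ induces an isomorphism $H^k(\mathcal B)\cong H^k(\mathcal A(N))$ for $k<n$.*

**Proof.** Let $\varphi=a+dr\wedge b\in\mathcal B^k$ be closed, and put $m:=2n+1-2k$. The squared norm of $\varphi$ is
$$\int\big(\|a(r)\|^2r^{m-2}+\|b(r)\|^2r^m\big)\,dr.$$
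In particular, $L^2$ forms on $N$ of degree less than $n$ pull back to $L^2$ forms on the cone. Also, if $k\ge n$ there is a sequence $r_j\to0$ with $a(r_j)\to0$ in $L^2(N)$. It can be chosen outside any given null set.

Suppose $k\le n$, so that $m\ge1$. For small $r$, the Cauchy-Schwarz inequality gives
$$\|R\varphi(r)\|^2\le C\int_r^\varepsilon u^{-m}\,du.$$
So $R\varphi$ is $L^2$ near the vertex, and $\varphi=P\varphi+dR\varphi$ by (3.1.1). For $k<n$ this shows that $P$ and pull-back are inverse to each other in cohomology.

For $k=n$ we have $a(r)-P\varphi=d_N(R\varphi(r))$ for almost every $r$. Taking $r=r_j$ shows that $P\varphi$ lies in the closure of $d\mathcal A^{n-1}(N)$. This space is closed: it is the range of a closed operator, and it has finite codimension in the space of closed forms. Hence $P\varphi=d\beta$ with $\beta\in\mathcal A^{n-1}(N)$, and $\varphi=d(\beta+R\varphi)$.

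Suppose $k>n$, so that $m\le-1$. The integral $\beta(r):=\int_0^rb(u)\,du$ converges, and $\|\beta(r)\|^2\le Cr^{1-m}$. So $\beta$ is $L^2$ near the vertex. Letting $j\to\infty$ in
$$a(r)-a(r_j)=d_N\int_{r_j}^rb(u)\,du$$
gives $\varphi=d\beta$. **q.e.d.**

### 3.2. Proof of Theorem (3.0.1).

By (0.2), cut-off functions of the radius in a flat model have bounded differential. Hence the sheaves $\mathcal L^k$ are fine, and their sections compute hypercohomology. Thus the second assertion follows from the first.

The flat models show that $Y$ is a union of strata, and that it is locally a product along each of them. Let $Y_n\subset Y$ be the union of the strata of complex codimension at most $n$, and let $j\colon Y_{n-1}\hookrightarrow Y_n$ be the inclusion. Deligne's formula [GM] reads
$$IC_Y|_{Y_n}\cong\tau_{\le n-1}Rj_*\big(IC_Y|_{Y_{n-1}}\big).\tag{3.2.1}$$
We prove by induction on $n$ that $\mathcal L^\bullet\cong IC_Y$ on $Y_n$. On $Y_0=S$, repeated use of (3.1.1) shows that $\mathcal L^\bullet$ resolves the constant sheaf.

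Let $p$ lie on a stratum of codimension $n\ge1$, and take a flat model $U\times(Z_0/\!/H^{\mathbf C})$ at $p$. Dilations preserve $Z_0\cap\mu_0^{-1}(0)$ and its orbit types. At a point $x$ of this set, the radial vector is orthogonal to $\mathfrak h_{\mathbf C}x$. Therefore near $p$ the stratum $S$ is identified with
$$B\times(0,\varepsilon)\times N,\qquad g_0=g_U+dr^2+r^2g_N.$$
Here $B\subset U$ is an open cube, $r$ now denotes the radius in $Z_0/\!/H^{\mathbf C}$, and $N$ is a Riemannian manifold of dimension $2n-1$, possibly disconnected. The closure of $N$ in the model is compact. By (0.2) we may use $g_0$ in place of $g$ to define $\mathcal L^\bullet$.

Remove the stratum $B\times\{0\}$ from this neighborhood of $p$. On relatively compact subsets of what remains, $g_0$ is comparable to a product metric. Applying (3.1.1) to the coordinates of $B$ and to $r$, we get
$$\mathcal H^k(Rj_*j^*\mathcal L^\bullet)_p\cong H^k(\mathcal A(N)).\tag{3.2.2}$$
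By the inductive hypothesis, the left-hand side is a stalk of $R^kj_*j^*IC_Y$. It is therefore finite-dimensional, and Lemma (3.1.2) applies to $N$.

On the full neighborhood of $p$, apply (3.1.1) to the coordinates of $B$, and then apply the lemma. We find that $\mathcal H^k(\mathcal L^\bullet)_p$ vanishes for $k\ge n$, and is isomorphic to $H^k(\mathcal A(N))$ for $k<n$. This isomorphism and (3.2.2) are induced by the same averaging operators. So the restriction map
$$\mathcal H^k(\mathcal L^\bullet)_p\to\mathcal H^k(Rj_*j^*\mathcal L^\bullet)_p$$
is an isomorphism for $k<n$.

On $Y_{n-1}$ the cohomology sheaves of $\mathcal L^\bullet$ vanish in degrees $\ge n$, by induction. It follows that
$$\mathcal L^\bullet|_{Y_n}\cong\tau_{\le n-1}Rj_*j^*\mathcal L^\bullet.$$
Comparing with (3.2.1) completes the induction. **q.e.d.**
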